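\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Ac}{{\mathcal{A}}}
\newcommand{\Cc}{{\mathcal{C}}}
\newcommand{\Gc}{{\mathcal{G}}}
\newcommand{\Hc}{{\mathcal{H}}}
\newcommand{\Jc}{{\mathcal{J}}}
\newcommand{\Kc}{{\mathcal{K}}}
\newcommand{\Nc}{{\mathcal{N}}}
\newcommand{\Oc}{{\mathcal{O}}}
\newcommand{\Pc}{{\mathcal{P}}}
\newcommand{\Tc}{{\mathcal{T}}}
\newcommand{\Vc}{{\mathcal{V}}}
\newcommand{\Rb}{{\mathbf{R}}}
\newcommand{\Lb}{{\mathbf{L}}}
\newcommand{\af}{{\mathfrak{a}}}
\newcommand{\bfr}{{\mathfrak{b}}}
\newcommand{\mf}{{\mathfrak{m}}}
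\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\lag}{lag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}

\begin{document}

\title{Multiplier Ideals and Equations in Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hartshorne's conjecture on complete intersections for
varieties whose ideals have subexponentially many generators, with no
restriction on degrees.  If a smooth complex subvariety of codimension
$c$ in $\P^n$ is not a complete intersection, then its homogeneous
ideal needs at least $\frac13\exp(n/170c^6)$ generators.  The module
of sections of a non-split vector bundle of small rank satisfies a
similar bound.  Both results come from Brian\c{c}on-Skoda theorems
whose exponents do not depend on the dimension.
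\end{abstract}


\maketitle

\section*{Introduction}

This paper concerns the number of equations of a projective variety of
small codimension, and the number of generators of a vector bundle of
small rank.  The first section is local.  There we attach an ideal to
such an object and show that it contains one of its own multiplier
ideals, with an exponent that depends only on the codimension or the
rank.  In the second section we turn this inclusion into exponential
lower bounds on projective space.

We work over $\C$, and we start with some background.

\subsection*{Small Rank and Small Codimension}
Tate resolutions \cite{EFS} and Weyman complexes \cite{CM} convert a
sheaf on $\P^n$ into matrices.  For suitable sheaves of rank $r$ one
obtains a determinantal formula for the $r$-th power of a resultant,
so the sheaves of small rank are the valuable ones.  For example, the
Horrocks-Mumford bundle yields Pfaffian formulas for certain
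resultants in five variables \cite{ES}.  In higher dimension this
approach meets a basic open question: do non-split bundles of small
rank exist at all?

Hartshorne \cite{Hartshorne} conjectured that every bundle of rank $2$
on $\P^n$ splits when $n \ge 7$, and that every smooth $X \subset
\P^n$ of codimension $c < n/3$ is a complete intersection.  Neither
statement is known even for $n$ very large.  The second one is known
when the degree of $X$, or the degrees of its equations, are small
compared with $n$; see \cite{Barth, Ran, BEL, IR, ESS}.

Without a bound on degrees, the basic criterion is due to Faltings
\cite{Faltings}: a smooth variety that is cut out as a scheme by at
most $n/2$ equations is a complete intersection.  There are
refinements by Netsvetaev \cite{Netsvetaev} and related algebraic
criteria by Huneke \cite{Huneke}.  For subcanonical local complete
intersections of codimension $2$, Arsie \cite{Arsie} allows $n-1$
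equations.  To our knowledge, all previous lower bounds for the number
of generators of the ideal of a counterexample are linear in $n$.
Counting scheme-theoretic equations cannot do better, since $n+1$ of
these always suffice.

\subsection*{Multiplier Ideals}
Let $\af$ be an ideal on a smooth variety of dimension $d$, and let
$\Jc(\af^t)$ denote its multiplier ideals.  Skoda's theorem
\cite[Section 9.6]{Laz} gives
\[
\Jc(\af^d) \subseteq \af,
\]
and in general the exponent $d$ cannot be lowered.  We will see that
for an ideal of finite colength, an inclusion $\Jc(\af^C) \subseteq
\af$ forces $\af$ to have at least $\frac15e^{d/C}$ generators.

\subsection*{Our Results}
Write $\mu(\cdot)$ for the minimal number of generators.  We prove the
following:
\begin{itemize}
\item If $X \subset \P^n$ is smooth of codimension $c$ and is not a
complete intersection, then its homogeneous ideal satisfies
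\[
\mu(I_X) \ge \tfrac13 \exp\Big(\frac{n+1}{170\,c^6}\Big).
\]
The same holds for subcanonical local complete intersections
(Theorem~\ref{varieties}).
\item If $\Vc$ is a bundle of rank $r$ on $\P^n$ that is not a sum of
line bundles, and $\bigoplus_k H^0(\Vc(k))$ has $\mu$ generators, then
\[
\binom{\mu}{r} \ge \frac15\Big(1+\frac1r\Big)^{n+1}
\]
(Theorem~\ref{bundles}).
\end{itemize}
Thus in fixed codimension the linear bound on $\mu(I_X)$ becomes
exponential, and the bound is still superpolynomial for $c \le
n^{1/6-\varepsilon}$.  In codimension $2$ the second statement gives
better constants.  For instance, the ideal of a counterexample in
$\P^{100}$ would need more than $10^8$ generators.  Hartshorne's
conjectures themselves remain open.

The reason behind both statements is that the determinants of $r$
sections of $\Vc$, or of $c$ equations of $X$, generate an ideal $\af$
of finite colength with $\Jc(\af^C) \subseteq \af$, where $C$ is
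independent of $n$.  For bundles this is Proposition~\ref{modules},
and for varieties it is Theorem~\ref{main}, the main result of
Section~1.

\section{Defect Ideals}

\subsection{Notation}
Let $(R,\mf)$ be the local ring of a smooth complex variety of
dimension $d \ge 2$ at a closed point, and let $U = \Spec R \setminus
\{\mf\}$.  Given a projective birational morphism $\pi : Y \to \Spec
R$ with $Y$ smooth, we put $Y_U = \pi^{-1}(U)$ and $\omega =
\Oc_Y(K_{Y/\Spec R})$.  For $\Gc$ in the bounded derived category of
coherent sheaves on $Y$, set
\[
\Rb(\Gc) = \Rb\Gamma(Y,\omega\otimes\Gc).
\]
The trace map identifies $\Rb(\Oc_Y)$ with $R$.  If $\pi$ is a log
resolution of $\af$ and $\af\Oc_Y = \Oc_Y(-E)$, then $\Jc(\af^t) =
H^0\Rb(\Oc_Y(-tE))$ for integers $t \ge 0$.

Lower indices are homological, so $\Hc_q = \Hc^{-q}$.  A complex of
$R$-modules is \emph{connective} if $H^i = 0$ for all $i > 0$.  We
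rely on two standard theorems:
\begin{itemize}
\item \emph{Kawamata-Viehweg vanishing} \cite[Theorem 1-2-3]{KMM}.
Let $P$ be smooth and projective over $\Spec R$.  Suppose that a line
bundle $\Nc$ on $P$ is $\Q$-linearly equivalent to $\Delta + B$, where
$\Delta$ has simple normal crossings and coefficients in $[0,1)$, and
$B$ is relatively nef and big.  Then $H^i(P,\omega_P\otimes\Nc) = 0$
for $i > 0$.
\item \emph{Grothendieck duality} \cite{RD}.  For a perfect complex
$N$ over $R$, there is a bijection
\begin{equation}
\label{duality}
\Hom_R(\Rb(\Gc),N) = \Hom_Y(\Gc,\Lb\pi^*N),
\end{equation}
compatible with restriction to $U$.  The identity of $\Lb\pi^*N$
corresponds to the isomorphism $\Rb(\Lb\pi^*N) \simeq N$ given by the
projection formula.
\end{itemize}

\subsection{Tensor Powers}
Let $N$ be a finitely generated $R$-module with $N = \Gamma(U,N)$, and
write $N^{[i]}$ for its $i$-th derived tensor power.  Let $\Gc$ be a
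bounded complex of vector bundles on $Y$, together with an isomorphism
$\theta : \Gc \simeq \Lb\pi^*N$ over $Y_U$.  Restriction to $Y_U$ and
the projection formula give maps
\[
\rho_i : \Rb(\Gc^{\otimes i}) \longrightarrow
\Rb\Gamma(U,N^{[i]}), \qquad i \ge 1.
\]

\begin{lemma}
\label{tensor}
If $\rho_1$ factors through a connective complex, then every $\rho_i$
factors through the natural map $N^{[i]} \to \Rb\Gamma(U,N^{[i]})$.
\end{lemma}

\begin{proof}
Since $\tau^{\le0}\Rb\Gamma(U,N) = N$, the map $\rho_1$ lifts to
$\Rb(\Gc) \to N$.  The module $N$ is perfect because $R$ is regular,
so \eqref{duality} turns this lift into a map $s : \Gc \to \Lb\pi^*N$
that extends $\theta$.  Then $s^{\otimes i} : \Gc^{\otimes i} \to
\Lb\pi^*N^{[i]}$ extends $\theta^{\otimes i}$.  Applying
\eqref{duality} again, we get a map $\Rb(\Gc^{\otimes i}) \to N^{[i]}$
that agrees with $\rho_i$ over $U$.  This is the required lift, since
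a map into $\Rb\Gamma(U,N^{[i]})$ is determined by its restriction to
$U$.
\end{proof}

\begin{remark}
Lemma~\ref{tensor} is a form of the subadditivity theorem of Demailly,
Ein and Lazarsfeld \cite{DEL}.  Derived category treatments of
subadditivity and of multiplier ideals appear in \cite{IMSW} and
\cite{McDonald}.
\end{remark}

\subsection{Reflexive Modules}
The case of modules is short and serves as a model for the rest of the
section.  Let $M$ be a reflexive $R$-module of rank $r$ that is
locally free on $U$.  Since $R$ is factorial, $(\bw^rM)^{**} \simeq
R$.  The image $\af$ of the resulting map $\det : \bw^rM \to R$ will
be called the \emph{\bfseries defect ideal} of $M$.  It is trivial on
$U$ and is generated by $\binom{\mu(M)}{r}$ elements.

If $\af = R$, then some $r$ elements of $M$ have unit determinant.
They give a map $R^r \to M$ that is an isomorphism on $U$, and hence
an isomorphism.  So $\af$ is $\mf$-primary unless $M$ is free.

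\begin{proposition}
\label{modules}
The defect ideal of $M$ satisfies $\Jc(\af^{r+1}) \subseteq \af$.
\end{proposition}

\begin{proof}
Let $\pi$ be a log resolution of $\af$ that is an isomorphism over
$U$, and write $\af\Oc_Y = \Oc_Y(-E)$.  Choose $\mu$ generators of
$M$.  Their determinants generate $\Oc_Y(-E)$ and satisfy the
Pl\"ucker relations.  They therefore define a quotient bundle $\Vc$ of
$\Oc_Y^\mu$ that extends $M|_U$ and has $\det\Vc = \Oc_Y(-E)$.

Put $\Gc = \Vc\otimes\det\Vc$.  On the bundle $P = \P(\Vc)$ of rank
one quotients, $\Oc_P(1)$ is nef and big over $\Spec R$.  As in the
vanishing theorem of Griffiths \cite{Griffiths}, it follows that
\[
\Rb(\Gc) \simeq \Rb\Gamma(P,\omega_P\otimes\Oc_P(r+1))
\]
is connective.  By Lemma~\ref{tensor}, the map
\[
H^0\Rb(\Gc^{\otimes r}) \longrightarrow \Gamma(U,M^{\otimes r})
\xrightarrow{\ \det\ } \Gamma(U,\Oc_U) = R
\]
factors through $M^{\otimes r}$, so its image lies in $\af$.  In
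characteristic $0$, the map $\Vc^{\otimes r} \to \det\Vc$ splits.
Hence $\Oc_Y(-(r+1)E)$ is a summand of $\Gc^{\otimes r}$, and on this
summand the displayed map is the inclusion of $\Jc(\af^{r+1})$ in $R$.
\end{proof}

The exponent is optimal.  If $d = r+1$ and $M$ is the cokernel of the
map $R \to R^{d}$ given by a regular system of parameters, then $\af =
\mf$ and $\Jc(\af^r) = R$.

\subsection{Main Theorem}
For the rest of the section, $I \subset R$ is an ideal of height $c$,
where $2 \le c \le d-2$, such that:
\begin{enumerate}
\item[(a)] $\mf$ is not an associated prime of $R/I$;
\item[(b)] $I$ is locally generated by $c$ elements on $U$;
\item[(c)] the line bundle $\bw^c(I/I^2)$ on $X_U = V(I)\cap U$ is
trivial.
\end{enumerate}
By (a), we have $I = \Gamma(U,I)$ and $R/I \subseteq \Gamma(U,R/I)$.

Let $\mu = \mu(I)$.  Taking general linear combinations, we may choose
generators $g_1,\dots,g_\mu$ such that $g_S = (g_i)_{i\in S}$ is a
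regular sequence for every set $S$ of $c$ indices.  Let $G =
(\bw^\bullet R^\mu,\partial)$ be the Koszul complex, with $\partial
e_i = g_i$.  Its $c$-th cohomology is
\[
H^c(\Hom(G,R)) \simeq \Ext^c_R(R/I,R) \simeq \Hom_R(R/I,R/(g_S)).
\]
This module equals its module of sections over $U$, because $R/(g_S)$
has depth at least $2$.  On $U$ it is the dual of the line bundle in
(c).  So there is a linear form
\[
p : \bw^cR^\mu \longrightarrow R, \qquad p\circ\partial = 0,
\]
whose class generates it on $U$.  Write $p_S = p(e_S)$.

\begin{definition}
The \emph{\bfseries defect ideal} of $I$ is $\af = I + (p_S : |S| =
c)$.
\end{definition}

When $R/I$ is normal, $\af/I$ is the l.c.i.\ defect ideal used by
Kawakita \cite{Kawakita}.

\begin{lemma}
\label{basic}
The form $p$ has the following properties:
\begin{enumerate}
\item For $j \notin S$, the vector $\sigma_{S,j} = \sum_{l\in
S\cup\{j\}} \pm\, p_{(S\cup\{j\})\setminus\{l\}}\,e_l$, with
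alternating signs, satisfies $\partial\sigma_{S,j} = 0$.  In
particular, $p_SI \subseteq (g_S)$.
\item The Pl\"ucker quadrics evaluated at $p$ belong to $I$.
\item There is a homomorphism $\delta : I^{\otimes c} \to R/I$ with
image $\af/I$ that sends $g_{i_1}\otimes\cdots\otimes g_{i_c}$ to
$p(e_{i_1}\wedge\cdots\wedge e_{i_c})$.
\item Either $I$ is generated by $c$ elements, or $\af$ is
$\mf$-primary.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) restates $p(\partial e_{S\cup\{j\}}) = 0$.  Near a point of
$X_U$, change the basis of $R^\mu$ so that the generators become
$g_1,\dots,g_c,0,\dots,0$.  Relations on a regular sequence have their
coefficients in the ideal it generates.  So in this basis, (1) shows
that $p_S \in I$ for $S \ne \{1,\dots,c\}$.  The remaining coordinate
is a unit, since the class of $p$ is a generator.  Thus on $X_U$ the
form $p$ is the composite of $\bw^cR^\mu \to \bw^c(I/I^2)$ with a
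trivialization.

As $R/I \subseteq \Gamma(U,R/I)$, this proves (2) and (3).  It also
shows that $\af$ is trivial on $U$.  If $\af = R$, then some $p_S$ is
a unit, and $I = (g_S)$ by (1).
\end{proof}

We can now state the analog of Proposition~\ref{modules}.

\begin{theorem}
\label{main}
The defect ideal of $I$ satisfies $\Jc(\af^{170c^5}) \subseteq \af$.
\end{theorem}

The difficulty is that $I/I^2$ need not extend to a bundle on $U$.  We
will find a bundle on a divisor in $Y$, prove a vanishing theorem for
it, and transfer that theorem to a resolution of $I$ at the price of a
bounded twist.  From now on we assume that $\af$ is $\mf$-primary,
since otherwise $\af = R$.

\subsection{A Vector Bundle on a Divisor}
By adjoining variables of degree at least $2$ as in \cite{Tate},
enlarge $G$ to a differential graded algebra $F$ that is a free
resolution of $R/I$, with each $F_q$ of finite rank.  For $b \ge c$,
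the module $\coker(F_{b+1}\to F_b)$ is locally free on $U$.

Put $\bfr = \af^2+I$.  Choose a simultaneous log resolution $\pi : Y
\to \Spec R$ of $I$, $\af$, $\bfr$ and the first nonzero Fitting
ideals of these cokernels for $b = c+2$ and $b = c+4$.  We take $\pi$
to be an isomorphism away from $V(I)$.  By \cite[Lemma 1]{Lipman}, the
pullbacks of the two cokernels are locally free modulo torsion.  Write
\[
I\Oc_Y = \Oc_Y(-D), \quad \af\Oc_Y = \Oc_Y(-E), \quad
\bfr\Oc_Y = \Oc_Y(-W), \quad Z = D-W.
\]
Then $E \le W \le D$, and $E$ and $W$ do not meet $Y_U$.

The equation $\Oc_Y(-W) = \Oc_Y(-2E)+\Oc_Y(-D)$ says that the
effective divisors $2E-W$ and $Z$ are disjoint.  So near $Z$ we have
$W = 2E$, and by Nakayama's lemma the $p_S$ generate $\Oc_Y(-E)$
there.  By Lemma~\ref{basic}(2), the Pl\"ucker quadrics in the $p_S$
vanish on the scheme $Z$ as sections of $\Oc_Y(-2E)$.  We therefore
obtain a morphism from $Z$ to a Grassmannian, that is, a quotient
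bundle of rank $c$
\begin{equation}
\label{bundleV}
\Oc_Z^\mu \longrightarrow \Vc, \qquad
\det\Vc = \Oc_Z(-E), \qquad e_S \longmapsto p_S.
\end{equation}
Where $p_S$ generates $\Oc_Y(-E)$, the $e_i$ with $i \in S$ form a
basis of $\Vc$.  By Cramer's rule, the vectors $\sigma_{S,j}/p_S$
generate the kernel of \eqref{bundleV} there.

For integers $j,k \ge 0$, we use the notation
\[
\Gc(j,k) = \Gc\otimes\Oc_Y(-jD-kW), \qquad
H^i(\Gc;j,k) = H^i\Rb(\Gc(j,k)).
\]
We also fix $k_0 = c^2+1$.

\begin{proposition}
\label{vanishing}
If $0 \le m \le c^2$, $j \ge 0$ and $k \ge k_0$, then
$H^i(\Vc^{\otimes m};j,k) = 0$ for all $i > 0$.
\end{proposition}

\begin{proof}
Since $R$ is factorial, there is an effective exceptional divisor
whose negative is $\pi$-ample.  Scaling and perturbing it, we find a
$\Q$-divisor $B$ supported on $D$, with coefficients in $(0,1)$, such
that $-B$ is $\pi$-ample.  As $t$ runs from $0$ to $1$, the divisor
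$Z_t = \lfloor tZ+B\rfloor$ increases from $0$ to $Z$.  If the
coefficients of $B$ are general, each jump adds one prime component
$T$ of $Z$.  So $\Oc_Z$ has a finite filtration whose quotients are
the sheaves $\Oc_T(T-Z_t)$ attached to the jumps.

By adjunction, the corresponding quotient of $\omega\otimes
\Vc^{\otimes m}(j,k)$ is
\begin{equation}
\label{layer}
\omega_T\otimes(\Vc\otimes\det\Vc)^{\otimes m}\otimes\Nc, \qquad
\Nc = \Oc_T(-Z_t-jD-kW+mE).
\end{equation}
Let $\Delta$ be the fractional part of $tZ+B$.  It does not contain
$T$, so $\Delta|_T$ has simple normal crossings and coefficients in
$[0,1)$.  Since $W = 2E$ near $T$, we have
\[
\Nc \sim_\Q \Delta|_T +
\big({-B}-(j+t)D-(k-t-\tfrac m2)W\big)\big|_T.
\]
The last divisor is ample over $\Spec R$, because $-D$ and $-W$ are
globally generated and $k-t-m/2 \ge 0$.

Let $P$ be the $m$-fold fiber product of $\P(\Vc|_T)$ over $T$.  Then
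\eqref{layer} is the derived direct image of
$\omega_P\otimes\Oc_P(c+1,\dots,c+1)\otimes\Nc$.  The line bundle
$\Oc_P(c+1,\dots,c+1)$ is globally generated and ample over $T$, so it
becomes ample over $\Spec R$ after adding the pullback of an ample
$\Q$-divisor on $T$.  Kawamata-Viehweg vanishing on $P$ now shows that
\eqref{layer} has no higher cohomology.
\end{proof}

\subsection{Vanishing up to a Twist}
The inclusion $\Oc_Y(-W) \subseteq \Oc_Y$ gives natural maps
$\Gc(j,k+a) \to \Gc(j,k)$.  We refer to applying such a map as
\emph{lowering $k$ by $a$}.

\begin{definition}
We write $\lag(\Gc) \le a$ if, for all $j \ge 0$ and $k \ge k_0$, the
map
\[
\Rb(\Gc(j,k+a)) \longrightarrow \Rb(\Gc(j,k))
\]
factors through a connective complex.
\end{definition}

In this situation, every class in $H^i(\Gc;j,k+a)$ with $i > 0$
vanishes when $k$ is lowered by $a$.  The sheaf $\Oc_Y$ has lag $0$ by
Kawamata-Viehweg vanishing.  By Proposition~\ref{vanishing}, so does
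any direct sum of summands of the sheaves $\Vc^{\otimes m}$ with $m
\le c^2$.  Passing from $\Gc$ to $\Gc(j,k)$ or to $\Gc[1]$ does not
increase the lag.  Finally, $\lag(\Gc) \le a$ whenever $\Gc(0,a) \to
\Gc$ is zero.

\begin{lemma}
\label{lag}
Let $\Gc' \to \Gc \to \Gc''$ be an exact triangle.
\begin{enumerate}
\item We have $\lag(\Gc) \le \lag(\Gc')+\lag(\Gc'')$.
\item If $\Gc' \to \Gc$ factors through $\Pc$, then $\lag(\Gc) \le
\lag(\Pc)+\lag(\Gc'')$.
\item If the kernel and cokernel of a map of sheaves $\varphi : \Nc
\to \Hc$ are killed by $\Oc_Y(-aW)$, then $\lag(\Hc) \le
\lag(\Nc)+2a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $a'$ and $a''$ bound the lags of $\Gc'$ and $\Gc''$.
Apply $\Rb$ to the twists of the triangle by $(j,k+a'+a'')$,
$(j,k+a')$ and $(j,k)$.  This gives triangles $X_i' \to X_i \to X_i''$
for $i = 1,2,3$, each mapping to the next.  The maps $X_1'' \to X_2''$
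and $X_2' \to X_3'$ factor through connective complexes $P''$ and
$P'$.

The map $X_1 \to X_2$ then factors through the homotopy pullback
$\widetilde X$ of $X_2 \to X_2'' \leftarrow P''$, which lies in a
triangle $X_2' \to \widetilde X \to P''$.  The composite $X_2' \to
\widetilde X \to X_3$ factors through $P'$.  Hence $\widetilde X \to
X_3$ factors through the homotopy pushout of $P' \leftarrow X_2' \to
\widetilde X$.  This pushout is an extension of $P''$ by $P'$, so it
is connective.

For (2), the homotopy pushout of $\Pc \leftarrow \Gc' \to \Gc$ is an
extension of $\Gc''$ by $\Pc$, and the identity of $\Gc$ factors
through it.  Now use (1).  For (3), apply (1) to the triangles $\Nc
\to \operatorname{im}\varphi \to (\ker\varphi)[1]$ and
$\operatorname{im}\varphi \to \Hc \to \coker\varphi$.
\end{proof}

\subsection{Truncated Resolutions}
Lags add up over the homology sheaves of a complex, so we need
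complexes whose length is bounded in terms of $c$.  For $b \in
\{c+2,c+4\}$, let $\Ac_b$ be the complex of vector bundles
\[
0 \longrightarrow
\frac{\coker(\pi^*F_{b+1}\to\pi^*F_b)}{\text{torsion}}
\longrightarrow \pi^*F_{b-1} \longrightarrow \cdots \longrightarrow
\pi^*F_0 \longrightarrow 0.
\]
This is a quotient of $\pi^*F$.  Truncations of this kind have the
following property:
\begin{equation}
\label{homotopy}
\text{a function that is null-homotopic before truncation remains so
after it.}
\end{equation}
Indeed, one keeps the homotopy below the top degree and replaces it by
zero in the top degree.

Let $F^+$ be the resolution of $I$ given by $F^+_q = F_{q+1}$ for $q
\ge 0$.  Define $G^+$ and $\Kc_b = \Ac_b^+$ in the same way, so that
$\Ac_b$ is the cone of a map $\Kc_b \to \Oc_Y$.  Over $Y_U$, the
quotient maps give isomorphisms
\begin{equation}
\label{overU}
\Ac_b \simeq \Lb\pi^*(R/I), \qquad \Kc_b \simeq \Lb\pi^*I,
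\end{equation}
because $F$ is locally split exact on $U$ in degrees above $c$.

\begin{lemma}
\label{homology}
Let $1 \le i \le c$, and put $\bw^+\Vc =
\bigoplus_{q\ge1}\bw^q\Vc$, with $\bw^q\Vc$ in degree $q-1$.  The
inclusion $G^+ \subseteq F^+$ induces a map of graded sheaves
\[
\alpha : (\bw^+\Vc)^{\otimes i}(0,1) \longrightarrow
\Hc_\bullet(\Kc_b^{\otimes i}\otimes\Oc_Z)
\]
whose kernel and cokernel are killed by $\Oc_Y(-cW)$.  Consequently
each homology sheaf of $\Kc_b^{\otimes i}\otimes\Oc_Z$ has lag at most
$2c$.
\end{lemma}

\begin{proof}
The differential of $G$ vanishes on $Z$, so there is a map
\begin{equation}
\label{cycles}
(G^+)^{\otimes i}\otimes\Oc_Z \longrightarrow
\Hc_\bullet(\Kc_b^{\otimes i}\otimes\Oc_Z).
\end{equation}
Work near a point of $Z$ at which $p_S$ generates $\Oc_Y(-E)$, so that
$p_S^2$ generates $\Oc_Y(-W)$.  The kernel of the surjection
$G^+\otimes\Oc_Z \to \bw^+\Vc$ is generated by the elements
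$(\sigma_{S,j}/p_S)\wedge w$ with $w \in G$.  Since $F$ is acyclic,
$\sigma_{S,j} = \partial x$ for some $x \in F_2$.  On $Z$ we have
$\partial w = 0$, so $\sigma_{S,j}\wedge w = \partial(xw)$ is a
boundary.  It follows that \eqref{cycles} vanishes on $p_S$ times the
kernel of the surjection onto $(\bw^+\Vc)^{\otimes i}$.  Composing
\eqref{cycles} with the natural map $\Oc_Z(-W) \to \Oc_Z$ therefore
gives a globally defined map $\alpha$.

Let $G_S \subseteq G$ be the Koszul complex of $g_S$.  In our
neighborhood, $G_S^+\otimes\Oc_Z = \bw^+\Vc$, and $\alpha$ is $p_S^2$
times the map induced on homology by
\begin{equation}
\label{localmodel}
(G_S^+)^{\otimes i}\otimes\Oc_Z \longrightarrow
\Kc_b^{\otimes i}\otimes\Oc_Z.
\end{equation}
The cone of $G_S^+ \to F^+$ is a free resolution of $I/(g_S)$.  So
$p_S$ is null-homotopic on it, by Lemma~\ref{basic}(1).  The terms
coming from $G_S^+$ lie in degrees at most $c$, and $c < b-1$.  Hence
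the cone of $\pi^*G_S^+ \to \Kc_b$ is the truncation in degree $b-1$
of the pullback of this resolution.  By \eqref{homotopy}, $p_S$ is
null-homotopic on it as well.

Changing one tensor factor at a time, we write \eqref{localmodel} as a
composite of $i$ maps, and $p_S$ is null-homotopic on the cone of
each.  So the kernel and cokernel of $\alpha$ are killed by
$p_S^{i+2}$, and $i+2 \le 2c$.  The graded pieces of
$(\bw^+\Vc)^{\otimes i}$ are sums of summands of sheaves $\Vc^{\otimes
m}$ with $m \le c^2$, so Lemma~\ref{lag}(3) gives the last assertion.
\end{proof}

From now on, set
\[
\Kc = \Kc_{c+4}, \qquad \Ac = \Ac_{c+2}, \qquad
a = 6c^3, \qquad \ell = c+5.
\]
For $1 \le i \le c$, the complex $\Kc_b^{\otimes i}\otimes\Oc_Z$ has
at most $c(c+3)+1$ nonzero homology sheaves, all in nonnegative
homological degrees, and $2c(c(c+3)+1) \le a-1$.  So Lemmas~\ref{lag}
and \ref{homology} give
\begin{equation}
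\label{lagZ}
\lag(\Kc_b^{\otimes i}\otimes\Oc_Z) \le a-1, \qquad
\lag\big(\tau_{\ge1}(\Kc_b^{\otimes i}\otimes\Oc_Z)\big) \le a-1.
\end{equation}

\begin{proposition}
\label{lagK}
The natural map $\Ac(\ell,0) \to \Ac$ is zero, and
$\lag(\Kc^{\otimes i}) \le i\ell a$ for $1 \le i \le c$.
\end{proposition}

\begin{proof}
Elements of $I$ are null-homotopic on $F$, and hence on $\Ac_b$.  So
$\Ac_b(1,0) \to \Ac_b$ is zero on homology sheaves.  A composite of
$b+1$ maps with this property, between complexes concentrated in
degrees $0,\dots,b$, is zero in the derived category.  Thus
$\Ac_b(\ell,0) \to \Ac_b$ vanishes for both values of $b$.

From the triangle $\Ac_{c+4}[-1] \to \Kc \to \Oc_Y$, we conclude that
$\Kc(\ell,0) \to \Kc$ factors through $\Oc_Y(\ell,0)$.  Therefore
$\Kc^{\otimes i}(i\ell,0) \to \Kc^{\otimes i}$ factors through
$\Oc_Y(i\ell,0)$, which has lag $0$.  The cone of this map is an
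iterated extension of $i\ell$ complexes of the form $(\Kc^{\otimes
i}\otimes\Oc_D)(j,0)$.  In the exact sequence
\begin{equation}
\label{DZ}
0 \longrightarrow \Oc_W(-Z) \longrightarrow \Oc_D \longrightarrow
\Oc_Z \longrightarrow 0,
\end{equation}
the first term is killed by $\Oc_Y(-W)$.  With \eqref{lagZ}, this
gives $\lag(\Kc^{\otimes i}\otimes\Oc_D) \le a$.  The result now
follows from Lemma~\ref{lag}.
\end{proof}

\subsection{The Determinant Map}
Lift the map $\delta$ of Lemma~\ref{basic}(3) to a chain map
$(F^+)^{\otimes c} \to F$.  The kernel of $\pi^*(F^+)^{\otimes c} \to
\Kc^{\otimes c}$ lies in degrees at least $c+3$, where $\Ac$ is zero.
So the lift descends to a chain map
\[
\delta : \Kc^{\otimes c} \longrightarrow \Ac.
\]
Let $\Cc$ be its cone.  The next result replaces the splitting of
$\Vc^{\otimes r} \to \det\Vc$ in the proof of
Proposition~\ref{modules}.

\begin{proposition}
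\label{cone}
For $k \ge k_0$, the map
\[
H^0(\Cc;0,k+(c+4)\ell a) \longrightarrow H^0(\Cc;0,k)
\]
is zero.
\end{proposition}

\begin{proof}
Throughout the proof, the last index is lowered several times but
stays at least $k_0$.

\medskip

\noindent {\bf Step 1:} We show that for any $j \ge 0$, every class in
$H^0(\Cc\otimes\Oc_Z;j,k)$ vanishes when $k$ is lowered by $3a+2$.  We
omit $j$ and $k$ from the notation and put $\Tc = \Kc^{\otimes
c}\otimes\Oc_Z$.  There is an exact sequence
\[
H^0(\Tc) \xrightarrow{\ \delta\ } H^0(\Ac\otimes\Oc_Z)
\longrightarrow H^0(\Cc\otimes\Oc_Z) \longrightarrow H^1(\Tc).
\]
By \eqref{lagZ}, after lowering $k$ by $a$ our class comes from some
$u \in H^0(\Ac\otimes\Oc_Z)$.  Since $F_1 \to F_0$ vanishes on $Z$, we
have
\[
\Ac\otimes\Oc_Z = \Oc_Z \oplus (\Kc_{c+2}\otimes\Oc_Z)[1].
\]
Let $u_0 \in H^0(\Oc_Z)$ be the first component of $u$.

By \eqref{bundleV} and the definition of $\delta$, the composite
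\[
\Vc^{\otimes c}(0,1) \xrightarrow{\ \alpha\ } \Hc_0(\Tc)
\xrightarrow{\ \delta\ } \Oc_Z
\]
is the split surjection onto $(\det\Vc)(0,1) = \Oc_Z(-E-W)$ followed
by the natural map to $\Oc_Z$.  As $E \le W$, the natural map
$\Oc_Z(0,2) \to \Oc_Z$ factors through $\Hc_0(\Tc)$.  So after
lowering $k$ by $2$, the class $u_0$ lifts to $H^0(\Hc_0(\Tc))$.  The
obstruction to lifting it further to $H^0(\Tc)$ lies in
$H^1(\tau_{\ge1}\Tc)$.  By \eqref{lagZ}, lowering $k$ by $a$ removes
the obstruction, and we obtain a lift $v \in H^0(\Tc)$.

Now $u-\delta(v)$ lies in the summand $H^1(\Kc_{c+2}\otimes\Oc_Z)$.
By \eqref{lagZ}, it vanishes after lowering $k$ by $a$ once more.
This finishes Step~1.

\medskip

\noindent {\bf Step 2:} By Step~1 and \eqref{DZ}, every class in
$H^0(\Cc\otimes\Oc_D;j,k)$ vanishes when $k$ is lowered by $3a+3$, and
$3a+3 \le 4a$.  So after lowering $k$ by $4a$, any class in
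$H^0(\Cc;j,k)$ lifts to $H^0(\Cc;j+1,k-4a)$.

Start with $w \in H^0(\Cc;0,k+(c+4)\ell a)$ and repeat this $\ell$
times.  We find that the image of $w$ in $H^0(\Cc;0,k+c\ell a)$ comes
from a class in $H^0(\Cc;\ell,k+c\ell a)$.  By Proposition~\ref{lagK},
the boundary of that class vanishes in $H^1(\Kc^{\otimes c};\ell,k)$.
So the image of $w$ in $H^0(\Cc;0,k)$ comes from $H^0(\Ac;\ell,k)$.
It is zero because $\Ac(\ell,0) \to \Ac$ is zero.
\end{proof}

\subsection{Proof of the Main Theorem}
It remains to combine Lemma~\ref{tensor} with the last two
propositions.

\begin{proof}[Proof of Theorem~\ref{main}]
Put $k_1 = k_0+\ell a$.  We apply Lemma~\ref{tensor} to $N = I$ and
$\Gc = \Kc(0,k_1)$, using the isomorphism \eqref{overU}.  Since $W$
does not meet $Y_U$, the map $\rho_1$ factors through
$\Rb(\Kc(0,k_0))$.  By Proposition~\ref{lagK}, it therefore factors
through a connective complex.  So $\rho_c$ factors through $I^{[c]}$,
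whose $H^0$ is $I^{\otimes c}$.  It follows that the composite
\begin{equation}
\label{composite}
H^0(\Kc^{\otimes c};0,ck_1) \xrightarrow{\ \delta\ }
H^0(\Ac;0,ck_1) \longrightarrow \Gamma(U,R/I),
\end{equation}
in which the second map is restriction to $Y_U$, factors through
$\delta : I^{\otimes c} \to R/I$.  Its image thus lies in $\af/I$.

Let $C = ck_1+(c+4)\ell a$, and take $z \in \Jc(\bfr^C) =
H^0(\Oc_Y;0,C)$.  The map $\Oc_Y \to \Ac$ sends $z$ to a class in
$H^0(\Ac;0,C)$ whose restriction to $Y_U$ is $z \bmod I$.  By
Proposition~\ref{cone}, this class lies in the image of $\delta$ once
$k$ is lowered to $ck_1$.  So $z \bmod I$ lies in the image of
\eqref{composite}, and $z \in \af$.

Finally, since $c \ge 2$,
\[
C = c^3+c+6c^3(2c+4)(c+5) \le 85c^5.
\]
As $\af^2 \subseteq \bfr$, we conclude that $\Jc(\af^{170c^5})
\subseteq \Jc(\bfr^C) \subseteq \af$.
\end{proof}

\section{Generators of Varieties and Vector Bundles}

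We now apply Section~1 at the vertex of the affine cone over $\P^n$.
First we need to see what an inclusion $\Jc(\af^C) \subseteq \af$ says
about the size of $\af$.

\subsection{Counting Generators}
The length estimate in the next proof is modeled on one that Watanabe
and Yoshida used for Hilbert-Kunz multiplicities \cite{WY}.

\begin{proposition}
\label{count}
Let $R$ be as in Section~1, let $\af$ be $\mf$-primary, and suppose
that $\Jc(\af^C) \subseteq \af$ for an integer $C \ge 3$.  Then
\[
\mu(\af) \ge \frac15\Big(\frac{C}{C-1}\Big)^d \ge \frac15\,e^{d/C}.
\]
\end{proposition}

\begin{proof}
Put $\nu = \mu(\af)$.  By \cite[Theorem 6.8]{HY}, a general reduction
of $\Jc(\af^C)$ to positive characteristic is the test ideal
$\tau(\af^C)$ of the reduction.  So we may replace $R$ by an
$F$-finite regular local ring of dimension $d$, in which $\af$ is
$\mf$-primary, is generated by $\nu$ elements, and contains
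$\tau(\af^C)$.

Let $q$ be a power of the characteristic.  In a regular ring,
$\tau(\af^C)$ is the union over $q$ of the smallest ideals whose
$q$-th Frobenius powers contain $\af^{Cq}$ \cite[Section 2]{BMS}.
Hence $\af^{Cq} \subseteq \af^{[q]}$.  For $s \ge Cq$, the module
$\af^{[q]}/\af^s$ has $\nu$ generators and is killed by $\af^{s-q}$.
Therefore
\[
\operatorname{length}(R/\af^s) \le
\operatorname{length}(R/\af^{Cq}) +
\nu\operatorname{length}(R/\af^{s-q}).
\]
Take $s = \lceil tq\rceil$ for a real number $t \ge C$, and let $q \to
\infty$.  The leading term of the Hilbert-Samuel polynomial gives
\[
t^d \le C^d+\nu(t-1)^d.
\]
For $t = C(1+1/d)$, we have $t^d \ge 2C^d$ and
\[
(t-1)^d \le e^{C/(C-1)}(C-1)^d \le 5(C-1)^d.
\]
The proposition follows.
\end{proof}

\subsection{Varieties of Small Codimension}
Let $R$ be the local ring of $\C^{n+1}$ at the origin, so that $d =
n+1$.  Localizing a finitely generated graded module at the origin
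does not change its minimal number of generators.  A local complete
intersection $X \subset \P^n$ is \emph{subcanonical} if $\omega_X
\simeq \Oc_X(e)$ for some integer $e$.

\begin{theorem}
\label{varieties}
Let $X \subset \P^n$ have pure codimension $c$ and saturated
homogeneous ideal $I_X$.  Assume that $X$ is either a smooth variety
or a subcanonical local complete intersection.  If
\[
\mu(I_X) < \tfrac13\exp\Big(\frac{n+1}{170\,c^6}\Big),
\]
then $X$ is a complete intersection.
\end{theorem}

\begin{proof}
We may assume that $c \ge 2$.  The hypothesis forces $n \ge 2c+2$.  In
this range, the Picard group of a smooth $X$ is generated by
$\Oc_X(1)$, by the Barth-Larsen theorem (see \cite{Larsen} and
\cite[Section 3.2]{Laz}).  So $X$ is subcanonical in either case.  By
adjunction, the determinant of its conormal bundle is a power of
$\Oc_X(1)$, and hence is trivial on the punctured cone.  Thus $I =
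I_XR$ satisfies conditions (a), (b) and (c) of Section~1.

Suppose that $X$ is not a complete intersection, so that $\mu =
\mu(I_X) > c$.  The defect ideal $\af$ is then $\mf$-primary.  By
Theorem~\ref{main} and Proposition~\ref{count},
\[
\mu^c \ge \mu+\binom{\mu}{c} \ge \mu(\af) \ge
\frac15\exp\Big(\frac{n+1}{170\,c^5}\Big).
\]
Taking $c$-th roots contradicts the hypothesis, since $5^{1/c} < 3$.
\end{proof}

\subsection{Bundles of Small Rank}
For bundles, Proposition~\ref{modules} leads to much better constants.

\begin{theorem}
\label{bundles}
Let $\Vc$ be a vector bundle of rank $r$ on $\P^n$ that is not a
direct sum of line bundles.  If $\bigoplus_k H^0(\P^n,\Vc(k))$ is
generated by $\mu$ elements, then
\[
\binom{\mu}{r} \ge \frac15\Big(1+\frac1r\Big)^{n+1}.
\]
\end{theorem}

\begin{proof}
Here $r \ge 2$.  The localization $M$ of the module of sections is
reflexive and locally free on $U$, and it is not free.  So its defect
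ideal is $\mf$-primary and has at most $\binom{\mu}{r}$ generators.
By Proposition~\ref{modules}, we can apply Proposition~\ref{count}
with $C = r+1$.
\end{proof}

\begin{corollary}
\label{codim2}
Let $X \subset \P^n$ be a smooth variety of codimension $2$, where $n
\ge 6$.  If $X$ is not a complete intersection, then $\mu = \mu(I_X)$
satisfies
\[
\mu(\mu+1) \ge \tfrac35\big(\tfrac32\big)^n.
\]
\end{corollary}

\begin{proof}
By the Barth-Larsen theorem, $X$ is subcanonical.  Serre's
construction \cite[Chapter I, \S 5]{OSS} then gives a bundle $\Vc$ of
rank $2$ and an exact sequence
\[
0 \longrightarrow \Oc_{\P^n}(-e) \longrightarrow \Vc \longrightarrow
\mathcal{I}_X \longrightarrow 0.
\]
Every twist of this sequence is exact on global sections.  So the
module of sections of $\Vc$ is generated by $\mu+1$ elements.  It is
not free, since $I_X$ is not generated by two elements.  Now apply
Theorem~\ref{bundles}.
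\end{proof}

\subsection{The Remaining Cases}
Some dependence on the rank and the codimension is unavoidable.  The
tangent bundle of $\P^n$ has a module of sections with $n+1$
generators, and the ideal of the rational normal curve has
$\binom n2$.  We have not tried to optimize the exponent $6$ or the
constant $170$ in Theorem~\ref{varieties}.

The proofs use characteristic $0$ for resolution of singularities, for
Kawamata-Viehweg vanishing, and to split exterior powers off tensor
powers.  They do not apply in positive characteristic.

Finally, ideals with $\Jc(\af^C) \subseteq \af$ and $C$ small do exist
in every dimension: $\af = \mf^s$ satisfies $\Jc(\af^2) \subseteq \af$
for $s \ge d-1$.  So Theorem~\ref{main} alone does not exclude a
counterexample to Hartshorne's conjecture with exponentially many
equations.  To settle the conjecture for $n$ large compared with $c$,
it would suffice to show that such ideals do not occur as defect
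ideals.

\end{document}
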